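\documentclass[10pt, a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{Finite-Size Effects and Phase Coexistence\\ in Planar Neural Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bistable neural field equation keeps its two stable states over a whole interval of external inputs. We determine what remains of this interval in an infinite planar network of stochastic neurons with finite density $N$. The answer is governed by the finite-size correction to the speed of traveling waves. In the neural field equation, planar waves of all directions come to rest at the same input $I=0$. In the network, the wave with normal $\theta$ comes to rest at $I\approx\kappa(\theta)/N$, for an explicit function $\kappa$. We prove that for large $N$ the network has two distinct stationary states if $\min\kappa<NI<\max\kappa$, and that it is ergodic if $NI$ lies outside $[\min\kappa,\max\kappa]$, both up to polynomially small margins. Under an explicit condition on the gain function, $\kappa$ is nonconstant for an open and dense set of even kernels. Finite-size effects therefore shrink the range of bistability to a width of order $1/N$, but generically not to a point.
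\end{abstract}

\section{Introduction}

The voltage-based neural field equation \cite{amari,wc} with a constant external input $I$,
\begin{equation}\label{eq:nfe}
\partial_t u(z,t)=-u(z,t)+I+w\ast F(u(\cdot,t))(z),\qquad z\in\R^2,
\end{equation}
models the mean potential in a sheet of neurons with synaptic kernel $w$ and gain function $F$. For a steep sigmoid $F$ and an interval of inputs it has a stable state of low activity and a stable state of high activity, and traveling waves connect the two \cite{em}. This bistability is a standard model for persistent activity.

Equation (\ref{eq:nfe}) describes infinitely many neurons per unit area. Lang and Stannat \cite{ls} asked how a finite number of neurons affects its traveling waves. Starting from a Markov chain, they derived a stochastic neural field equation for these effects on bounded time intervals. On longer time scales, one-dimensional fronts with weak noise acquire a Brownian component and a small drift. This was proved for standing waves of Hawkes networks by Lu\c{c}on and Poquet \cite{lp}, and for fully pushed reaction-diffusion fronts by Etheridge, Forien, Hughes and Penington \cite{efhp}.

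All of these results let the system size diverge together with, or faster than, the observation time. They leave open the question that motivates the study of finite-size effects: \emph{is a network with a fixed finite density of neurons still bistable?} In an infinite network, noise creates droplets of every size of either state inside the other. Whether a state survives depends on whether such droplets shrink, and hence on the sign of the wave speed. Close to the input at which the deterministic speed vanishes, this sign is decided by finite-size effects.

We answer the question for a planar network of $N$ binary neurons per unit area. We compute the correction of order $1/N$ to the input at which a planar wave stands still, and find that it depends on the direction of the wave. This has a consequence at infinite times. Suppose the active state advances in one direction and retreats in another. Then an inactive droplet is squeezed to nothing along the first direction and an active droplet along the second, so both states are stable. Theorem \ref{thm:main} shows that this mechanism determines the set of inputs with two stationary states up to an error $O(N^{-1-\eta})$. Theorem \ref{thm:generic} shows that generically this set contains an interval of length of order $1/N$. The interaction is even and may have all symmetries of the square lattice.

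Section \ref{sec:pop} recalls the deterministic picture and discusses earlier work on phase coexistence. In section \ref{sec:mc} we introduce the network. In section \ref{sec:lin} we study the linearization at a standing wave and define $\kappa$. The main results are stated in section \ref{sec:phase}. Section \ref{sec:front} computes the motion of a planar wave in the network, and section \ref{sec:proof} derives the phase diagram from it.

\subsection*{Assumptions on the Parameters}

We assume that the gain function satisfies
\begin{enumerate}[(i)]
\item $F\in\mathcal C^\infty(\R)$, $0<F<1$, $F'>0$, and all derivatives of $F$ are bounded;
\item $F(u)-u$ has exactly three zeros $a_1<a<a_2$, and $F'(a)>1$;
\item the supremum of $F'$ over $(-\infty,a_1]\cup[a_2,\infty)$ is smaller than $1$;
\item $\int_{a_1}^{a_2}(F(u)-u)\,du=0$.
\end{enumerate}
For the usual sigmoids, (iv) just fixes the origin of the $I$-axis. An example is
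\begin{equation}\label{eq:example}
F(u)=\frac{\rho}{1+e^{-\alpha(u-\rho/2)}},\qquad 0<\rho\le1,\quad \alpha\rho>4 .
\end{equation}
A kernel is called \emph{admissible} if $w\in\mathcal C_c^\infty(\R^2)$, $w\ge0$, $w(0)>0$, $w(-z)=w(z)$ and $\int w=1$. All kernels below are admissible. We compare them in the norm $\|w\|_*=\|(1+|z|)^4w\|_{L^2}$.

\section{Bistability in Population Models}\label{sec:pop}

\subsection{Standing Waves}

For a unit vector $\theta$ we use coordinates $z=x\theta+y\theta^\perp$ and put $w_\theta(x)=\int w(x,y)dy$. By \cite{em,chen}, the one-dimensional equation with kernel $w_\theta$ has a monotone traveling wave between the stable states, unique up to translation. The sign of its speed does not depend on the kernel, and by (iv) the speed vanishes at $I=0$. So there is a unique nondecreasing $\phi=\phi_\theta$ with
\begin{equation}\label{eq:wave}
\phi=w_\theta\ast F(\phi),\qquad \phi(-\infty)=a_1,\quad\phi(\infty)=a_2,\quad\phi(0)=\tfrac12(a_1+a).
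\end{equation}
Put $A=F'(\phi)$. Then $\phi'=w_\theta\ast(A\phi')$, which implies $\phi'>0$. Since $A$ stays below $1$ outside a compact set, it also implies that $\phi'$ and its derivatives decay exponentially.

We write $w_n\rightsquigarrow w$ if $w_n\to w$ in $L^1$ and $\sup_n\|w_n\|_*<\infty$.

\begin{lemma}\label{lem:cont}
If $w_n\rightsquigarrow w$, the standing waves satisfy $\phi_n\to\phi$ uniformly and $\phi_n'\to\phi'$ in $L^1$.
\end{lemma}
\begin{proof}
By Helly's theorem a subsequence converges pointwise to a monotone solution $\bar\phi$ of $\bar\phi=w_\theta\ast F(\bar\phi)$ with $\bar\phi(0)=\frac12(a_1+a)$. Its limits are $a_1$ and some $b\in\{a,a_2\}$. As $w_\theta$ is even,
\[0=\int\big(w_\theta\ast F(\bar\phi)-F(\bar\phi)\big)F(\bar\phi)'dx=\int_{a_1}^b(u-F(u))F'(u)du=\int_{a_1}^b(u-F(u))du .\]
This excludes $b=a$. Hence $\bar\phi=\phi$, and by monotonicity the convergence is uniform. In $\phi_n'=(w_{n,\theta}-w_\theta)\ast F(\phi_n)'+w_\theta'\ast F(\phi_n)$ the first term tends to $0$ in $L^1$. The second is nonnegative, has integral $a_2-a_1$ and tends to $\phi'$ pointwise, so Scheff\'e's lemma applies.
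\end{proof}

\subsection{Phase Coexistence in the Literature}

Finite-size corrections to neural field equations on bounded time intervals are derived in \cite{bressloff,rb,ls,cdlo}, and Gaussian fluctuations of a flat interface in a particle system in \cite{fls}. These results do not concern stationary states.

For reversible dynamics the question belongs to equilibrium statistical mechanics. The Ising model with Kac interaction has two phases in the plane for large finite range \cite{cp,bz}, but only at zero external field. Neural dynamics is in general not reversible, and then no Gibbs measure is available.

For irreversible particle systems near a bistable mean-field limit, Durrett and Neuhauser \cite{dn} and Neuhauser \cite{neuhauser} showed that the sign of the limiting wave speed selects the prevailing state. Their block arguments require a nonzero limiting speed. This leaves out the neighborhood of the transition, which is the only place where coexistence can occur in our model.

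Toom \cite{toom} proved stability under small noise for cellular automata whose deterministic rule erodes finite islands. The resulting coexistence on open sets of parameters was stressed in \cite{bg,hjg}, and rules that squeeze droplets are studied in \cite{lr}. The idea that a direction-dependent point of equal stability produces such coexistence in a symmetric model is due to Liu, Guo and Evans \cite{lge}, who observed it in simulations of the quadratic contact process. In our setting the deterministic dynamics erodes at most one of the two states at a linear rate, and the erosion of both is created by the noise. To our knowledge, coexistence of this kind has not been proved before, nor has the coexistence region of an irreversible Kac-type model been identified on its natural scale.

\section{A Markov Chain Model for the Network}\label{sec:mc}

We use binary neurons with asynchronous updates, as in \cite{gs}. Unlike in the chain of \cite{ls}, whose rates vanish in equilibrium, these neurons keep fluctuating in both stable states.

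Let $N\in\mathbb N$. At each $j\in N^{-1/2}\Z^2$ there is a neuron with state $\sigma_t(j)\in\{0,1\}$. The potential is
\[U_t(z)=I+\frac1N\sum_jw(z-j)\sigma_t(j),\qquad z\in\R^2 .\]
Each neuron carries an independent Poisson process of \emph{marks} on $\R$ with rate $1$, and each mark has an independent uniform label in $[0,1]$. At a mark at time $t$, neuron $j$ is set to $1$ if the label is at most $F(U_{t-}(j))$, and to $0$ otherwise. We call the solutions \emph{trajectories}. They are monotone in the initial state and in $I$.

Starting from all zeros or all ones at time $-\infty$ gives the minimal and maximal stationary trajectories $\sigma^-\le\sigma^+$. Let $\nu^\pm$ be their laws at a fixed time and $m^\pm=E\sigma^\pm_0(0)$ their mean activities. The network is ergodic, meaning that it converges to a unique invariant law from every initial state, if and only if $m^-=m^+$ \cite[Ch.~III.2]{liggett}.

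\subsection{Conventions}

Throughout,
\[D=\log^2N,\qquad\tau=N^{1/100},\qquad\eta=\tfrac1{400},\qquad\delta=\tfrac1{4000},\qquad\eps=N^{-1/2+\delta}.\]
Constants $c,C>0$ do not depend on $N$. A quantity is \emph{negligible} if it is $O(N^{-k})$ for all $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Following \cite{eky}, we write $X\prec Y$ or $X=O_\prec(Y)$ if for every $\vartheta>0$ we have $|X|\le N^\vartheta Y$ w.o.p. All of this is uniform in parameters such as the neuron, the time and the direction.

\emph{Riemann sums.} For $m\ge3$, Poisson summation gives $|N^{-1}\sum_jf(j)-\int f|\le C_mN^{-m/2}\|\nabla^mf\|_{L^1}$.

\emph{Influence.} An influence path runs backward in time along a neuron and may jump, at a mark of that neuron, to any neuron within the range of $w$. Let $\mathcal I(j;s,t)$ be the set of neurons reached by such paths from $(j,t)$ down to time $s$. Then $\sigma_t(j)$ is determined by $\sigma_s$ on this set and by the marks there. The expected number of paths with $m$ jumps is at most $(CN(t-s))^m/m!$. Hence $\|\,|\mathcal I(j;s,t)|\,\|_{L^2}\le CN^3(1+t-s)^2$, and for $t-s\le N^{3/2}$ the set lies in the ball $B(j,N^3)$ w.o.p.

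\emph{Truncation.} In order to use supremum norms on the plane, we fix a ball $B$ of radius $N^6$. In the \emph{truncated network}, the neurons outside $B$ have states in $[0,1]$ which solve $\dot\sigma(j)=-\sigma(j)+F(U(j))$. By the bound on influence, the truncated and the original network agree w.o.p.\ within distance $N^6/2$ of the center for a time $N^{3/2}$. All derivatives of $U_t$ are bounded by constants. Replacing a Riemann sum by an integral, we get in the truncated network
\begin{equation}\label{eq:sde}
dU=\big(-U+I+w\ast F(U)+\text{negligible}\big)dt+dM,\qquad M=\frac1N\sum_{j\in B}w(\cdot-j)\,\mathsf m_j .
\end{equation}
The $\mathsf m_j$ are orthogonal martingales with jumps $\pm1$ and
\begin{equation}\label{eq:bracket}
d\langle\mathsf m_j\rangle=\big(\sigma(j)+F(U(j))-2\sigma(j)F(U(j))\big)dt\le dt .
\end{equation}

\emph{Suprema and derivatives.} The random fields built from $M$ below decay exponentially far from $B$. They have deterministic bounds $C_mN^C$ in $\mathcal C^m$, with $C$ independent of $m$. Thus a pointwise bound $\prec$ by a power of $N$ extends to the supremum over space and time by a union bound over a net of polynomial size. It extends to first derivatives by the interpolation inequality $\|v\|_{\mathcal C^1}\le C_m\|v\|_\infty^{1-1/m}\|v\|_{\mathcal C^m}^{1/m}$, and it implies the corresponding bound on all moments.

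\subsection{The Homogeneous States}

For a function $u$ on the plane, let $\omega^u_t(j)=1$ if the last mark of $j$ up to time $t$ has a label at most $F(u(j))$, and $\omega_t^u(j)=0$ otherwise. For fixed $t$ these variables are independent, and independent of later marks.

\begin{lemma}\label{lem:hom}
Let $I\ge-C/N$. For each neuron $j$ the following hold w.o.p.
\begin{enumerate}[(a)]
\item The trajectory started from all zeros at time $-2D$ satisfies $\sigma_0(j)\ge\omega_0^{a_1-\eps/2}(j)$.
\item The trajectory started from $\omega_0^{a_2-\eps}$ satisfies $U_t(j)\ge a_2-\eps$ and $\sigma_t(j)\ge\omega_t^{a_2-\eps}(j)$ for all $t\in[0,N^{3/2}]$.
\item For given $t\in[D,N^{3/2}]$, the trajectory in (b) and the one started from all ones at time $0$ agree at $(j,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (b) we may take $I=-C/N$ and truncate. By Freedman's inequality, $Y_t=\int^te^{-(t-s)}dM_s$ satisfies $\|Y_t\|_\infty\prec N^{-1/2}$. By (\ref{eq:sde}) and monotonicity of $F$, w.o.p.\ $\inf_z(U-Y)$ stays above the solution of $\dot u=-u+F(u-\eps')-\eps'$ with the same initial value, where $\eps'=N^{-1/2+\delta/2}$.

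In (a), this solution exceeds $a_1-\eps/4$ from time $-D$ on, and $j$ has a mark in $(-D,0]$ w.o.p. In (b), Hoeffding's inequality gives $U_0\ge F(a_2-\eps)-\eps'\ge a_2-(1-c)\eps$, and this level is a lower barrier for the differential equation.

For (c), let $p_t$ be the probability of disagreement at a given neuron. By (b) and assumption (iii), $\dot p_t\le-p_t+(1-c)p_t+\text{negligible}$. Hence $p_t$ is negligible for $t\ge D$.
\end{proof}

\section{Fluctuations around the Standing Wave}\label{sec:lin}

\subsection{The Linearized Equation}

Fix $\theta$ and let $W$ denote convolution with $w$. The linearization of (\ref{eq:nfe}) at $\phi$ is $\LL=-1+WA$. Put
\[Z=\int A\phi'^2dx,\qquad\psi=A\phi'/Z,\qquad\langle\psi,f\rangle(y)=\int\psi(x)f(x,y)dx .\]
Then $\LL\phi'=0$, $\langle\psi,\phi'\rangle=1$ and $w_\theta\ast\psi=\phi'/Z$. On functions of $x$ alone, $e^{t\LL}$ conserves $\langle\psi,\cdot\rangle$. The response to a single neuron at $z'$ is
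\[G_t(z,z')=\big(e^{t\LL}w(\cdot-z')\big)(z).\]
This is the kernel of $e^{-t}\sum_nt^n(WA)^nW/n!$, so it is symmetric.

We have $\LL=A^{-1/2}(K-1)A^{1/2}$ with the self-adjoint operator $K=A^{1/2}WA^{1/2}$. The Fourier transform in $y$ decomposes $K$ into self-adjoint operators $K_p$ on $L^2(\R)$, in which $W$ is replaced by convolution with $\hat w_p(x)=\int w(x,y)e^{-ipy}dy$.

\begin{lemma}\label{lem:spec}
There are $c,p_0>0$ such that $K_p\le1-c$ for $|p|\ge p_0$. For $|p|\le p_0$, the spectrum of $K_p$ above $1-c$ consists of a simple eigenvalue $\lambda_p\le1-cp^2$. Its normalized eigenfunction $A^{1/2}\phi_p$ can be chosen such that $p\mapsto\phi_p$ is $\mathcal C^2$ into $L^2\cap L^\infty$, $\phi_0=\phi'/\sqrt Z$ and $\phi_{-p}=\overline{\phi_p}$. The constants are uniform for large $n$ along any sequence $w_n\rightsquigarrow w$, and they are uniform in $\theta$.
\end{lemma}
\begin{proof}
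Choose $q<1$ such that $A_\infty=\min(A,q)$ equals $A$ outside a compact set. Replacing $A$ by $A_\infty$ changes $K_p$ by a compact operator, so the essential spectrum lies below $q$. As in \cite{ls2} we use the ground state representation: for $v=A^{1/2}\phi'f$,
\[\langle v,(1-K_p)v\rangle=\frac12\iiint(A\phi')(x)(A\phi')(x')\,w(x-x',y)\,|f(x)-e^{-ipy}f(x')|^2\,dy\,dx\,dx' .\]
Since $w>0$ near the origin, this vanishes only if $f=0$, or if $p=0$ and $f$ is constant. So $1$ is a simple isolated eigenvalue of $K_0$, and the spectrum of $K_p$ stays below $1$ for $p\neq0$. Moreover $K_p$ is smooth in $p$ and $\|K_p\|\to0$ as $|p|\to\infty$.

Perturbation theory gives $\lambda_p$ and $\phi_p$, where we take the normalized spectral projection of $A^{1/2}\phi_0$. The identity $\lambda_p\phi_p=\hat w_p\ast(A\phi_p)$ gives the regularity in $L^\infty$. For small $y_0$ and $|p|\le1$ we have $\int_{-y_0}^{y_0}|\xi-e^{-ipy}\xi'|^2dy\ge cp^2|\xi'|^2$ for all $\xi,\xi'\in\mathbb C$. Restricting the triple integral to a neighborhood of the origin therefore gives $1-\lambda_p\ge cp^2$.

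If $w_n\rightsquigarrow w$, then $(1+|z|)^2w_n$ converges in $L^1$. By Lemma \ref{lem:cont}, $K_p$ and its first two $p$-derivatives converge in norm, uniformly in $p$. Also $\|\partial_p^i\hat w_{n,p}\|_{L^2}$ is bounded for $i\le2$. As $\lambda_p$ is even and $\lambda_0=1$ for each $n$, the constants are uniform. Applying this to rotations of $w$, we get uniformity in $\theta$ by compactness.
\end{proof}

We split a function $f$ on the plane into a displacement of the wave and a remainder:
\[h_f=-\langle\psi,f\rangle,\qquad g_f=f+\phi'h_f,\qquad\|f\|_\sharp=\|\partial_yh_f\|_\infty+\|g_f\|_\infty+\|\partial_xg_f\|_\infty .\]
The seminorm $\|\cdot\|_\sharp$ does not see rigid translations. We call the functionals $f\mapsto f(z)$ \emph{of type $0$}, and the functionals $f\mapsto\partial_yh_f(y),\,g_f(z),\,\partial_xg_f(z)$ \emph{of type $1$}.

\begin{lemma}\label{lem:semi}
Let $\ell$ be of type $\iota\in\{0,1\}$ and $k_t(z')=\ell(G_t(\cdot,z'))$. Then
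\begin{equation}\label{eq:l2}
\|k_t\|_{L^2}^2\le C(1+t)^{-1/2-\iota}.
\end{equation}
For $t\le N$,
\begin{equation}\label{eq:linf}
\|e^{t\LL}f\|_\infty\prec\|f\|_\infty,\qquad\|e^{t\LL}f\|_\sharp\prec(1+t)^{-1/2}\|f\|_{\mathcal C^1}.
\end{equation}
In the truncated network, $X_t=\int_0^te^{(t-r)\LL}dM_r$ satisfies, for $s+t\le N$,
\begin{equation}\label{eq:noise}
\|X_t\|_\infty\prec N^{-1/2}(1+t)^{1/4},\qquad\|e^{s\LL}X_t\|_\sharp\prec N^{-1/2}(1+s)^{-1/4}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\ell$ be located at $y=0$. By symmetry of $G_t$ we have $k_t=e^{t\LL}k_0$. The function $k_0$ is bounded in $L^1\cap L^2$ and supported in a strip $|y'|\le C$. If $\iota=1$, then $\int k_0A\phi'=\ell(\phi')=0$, so the component of the Fourier transform of $k_0$ along $\phi_p$ is $O(|p|)$. Lemma \ref{lem:spec} and Plancherel's theorem give $\|k_t\|^2_{L^2}\le C\int|p|^{2\iota}e^{-cp^2t}dp+Ce^{-ct}$ for $t\geq1$, which proves (\ref{eq:l2}).

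Next we use Davies' exponential weights \cite{davies}. For $|\beta|\le1$, the symmetric part of $e^{\beta y}Ke^{-\beta y}$ has kernel $K(z,z')\cosh\beta(y-y')$ and is at most $1+C\beta^2$. Hence $\|e^{\beta y}k_t\|_{L^2}\le Ce^{C\beta^2t}$. Take $\beta=\pm(1+t)^{-1/2}$. On a fixed strip $|x'|\le C$, the region $|y'|>D\sqrt{1+t}$ then contributes negligibly to $\int|k_t|$. On the rest of the strip, the Cauchy-Schwarz inequality and (\ref{eq:l2}) bound this integral by $CD^{1/2}(1+t)^{-\iota/2}$. Now write
\[\partial_tk_t=(-1+WA_\infty)k_t+W(A-A_\infty)k_t .\]
The first operator generates an exponentially decaying semigroup on $L^1$, and $A-A_\infty$ is supported in a fixed strip. So $\|k_t\|_{L^1}\prec(1+t)^{-\iota/2}$. Together with
\[\ell(e^{t\LL}f)=e^{-t}\ell(f)+\int_0^te^{-(t-s)}\int k_sAf\,dz'\,ds\]
this proves (\ref{eq:linf}).

Finally, $\ell(e^{s\LL}X_t)=N^{-1}\sum_{j\in B}\int_0^tk_{s+t-r}(j)\,d\mathsf m_j(r)$. The equation $\partial_tk=-k+w\ast(Ak)$ shows that $k_t$ is bounded in every Sobolev space $H^m$. The stochastic integral thus has jumps $O(1/N)$, and its bracket is at most $N^{-1}\int_s^{s+t}\|k_r\|_{L^2}^2dr$ plus a negligible error. Freedman's inequality gives (\ref{eq:noise}).
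\end{proof}

\subsection{The Finite-Size Correction}

Let $\Gamma(m)=m(1-m)$, and put $\mu=\phi'F''(\phi)$ and $\gamma=\Gamma(F(\phi))$. Define
\begin{equation}\label{eq:kappa}
J(t)=\int_\R\int_{\R^2}\mu(x)\,G_t((x,0),z')^2\,\gamma(x')\,dz'\,dx,\qquad\kappa(\theta)=-\frac1{a_2-a_1}\int_0^\infty J(t)\,dt .
\end{equation}
The meaning of this formula is the following. Near the wave, neurons produce noise of intensity $2\gamma$. The curvature of $F$ turns the resulting variance of the potential into a mean input, and $\kappa(\theta)/N$ is the external input which cancels its effect on the position of the wave. The variance itself grows like $\sqrt t/N$, so the convergence of the integral relies on a cancellation.

\begin{lemma}\label{lem:J}
We have $|J(t)|\le C(1+t)^{-3/2}$. If $w_n\rightsquigarrow w$, then
\begin{equation}\label{eq:Jconv}
\int_0^\infty J_n(t)dt-\tfrac12J_n(0)\longrightarrow\int_0^\infty J(t)dt-\tfrac12J(0).
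\end{equation}
The function $\kappa(\theta)$ is continuous in $\theta$ and in $w$ with respect to $\|\cdot\|_*$, and $\kappa(-\theta)=\kappa(\theta)$.
\end{lemma}
\begin{proof}
Differentiating (\ref{eq:wave}) twice gives $\phi''=w_\theta\ast(A\phi''+F''(\phi)\phi'^2)$. Integrating against $A\phi'$ we find $\int\mu\phi'^2=0$. So $\int\mu|\phi_p|^2$ is an even $\mathcal C^2$ function of $p$ which vanishes at $0$, and it is therefore $O(p^2)$. By Plancherel's theorem in $y'$ and Lemma \ref{lem:spec},
\[J(t)=\frac1{2\pi}\int_{-p_0}^{p_0}\lambda_p^2e^{2t(\lambda_p-1)}\Big(\int\mu|\phi_p|^2\Big)\Big(\int\gamma|\phi_p|^2\Big)dp+O(e^{-ct}).\]
This proves the bound, uniformly along $w_n\rightsquigarrow w$.

Write $G_t(z,\cdot)=e^{-t}w(\cdot-z)+G'_t(z,\cdot)$, where
\[G'_t(z,\cdot)=\int_0^te^{-(t-s)}e^{s\LL}WA\,w(\cdot-z)\,ds .\]
The operators $W_n$, $A_n$ and $e^{s\LL_n}$ converge in norm on $L^2$, and $\|WA(w_n-w)(\cdot-z)\|_{L^2}\le C\|w\|_{L^2}\|w_n-w\|_{L^1}$. Hence $G'_{n,t}(z,\cdot)\to G'_t(z,\cdot)$ strongly in $L^2$, while $w_n\to w$ weakly in $L^2$. By Lemma \ref{lem:cont}, $\mu_n\to\mu$ in $L^1$ and $\gamma_n\to\gamma$ uniformly. Expanding the square in (\ref{eq:kappa}), we see that $J_n(t)-e^{-2t}J_n(0)$ converges for each $t$. Dominated convergence gives (\ref{eq:Jconv}).

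If $\|w_n-w\|_*\to0$, then also $J_n(0)\to J(0)$. This gives continuity in $w$ and, by rotation, in $\theta$. The symmetry holds because $w$ is even.
\end{proof}

\section{The Phase Diagram}\label{sec:phase}

\subsection{Coexistence and Ergodicity}

Let $\kappa_-=\min_\theta\kappa(\theta)$ and $\kappa_+=\max_\theta\kappa(\theta)$. Recall that $\eta=1/400$.

\begin{theorem}\label{thm:main}
The following hold for all sufficiently large $N$, with error terms $o(1)$ as $N\to\infty$ that are uniform in $I$.
\begin{enumerate}[(i)]
\item If $\kappa_-+N^{-\eta}\le NI\le\kappa_+-N^{-\eta}$, then $\nu^-\ne\nu^+$. Moreover $m^-=a_1+o(1)$ and $m^+=a_2+o(1)$.
\item If $NI\ge\kappa_++N^{-\eta}$, the network is ergodic and $m^\pm\ge a_2-o(1)$.
\item If $NI\le\kappa_--N^{-\eta}$, the network is ergodic and $m^\pm\le a_1+o(1)$.
\end{enumerate}
\end{theorem}

We prove this in section \ref{sec:proof}. The main ingredient is the following description of a single wave. Let $t_0=\tau\lceil N^{3/4}/\tau\rceil$ and $t_1=t_0+D$.

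\begin{proposition}\label{prop:front}
There is $\beta>0$ with the following property. Let $NI=\kappa(\theta)+\frac12N^{-\eta}$ and $b\in\R$, and put
\[u(z)=\phi(\theta\cdot z-b)-\eps,\qquad u'(z)=\phi(\theta\cdot z-b+\beta N^{-1/4-\eta})-\eps/2 .\]
If $|\theta\cdot j-b|\le N^5$, the trajectory started from $\omega^u_0$ satisfies $\sigma_{t_1}(j)\ge\omega^{u'}_{t_1}(j)$ w.o.p.
\end{proposition}

The proof in section \ref{sec:front} shows that, up to time $t_0$, the active state advances with speed $(a_2-a_1)(NI-\kappa(\theta))/(ZN)$ to leading order.

\subsection{The Coexistence Interval Is Generically Nonempty}

Put
\[\Delta(F)=\int_{a_1}^{a_2}F''(u)\Big(\Gamma(F(u))-\frac{\Gamma(a_1)+\Gamma(a_2)}2\Big)du .\]

\begin{theorem}\label{thm:generic}
Suppose $\Delta(F)\ne0$. Then the set of admissible kernels with $\kappa_-<\kappa_+$ is open and dense with respect to $\|\cdot\|_*$. The same holds within the class of kernels invariant under the symmetries of the square.
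\end{theorem}
\begin{proof}
Openness follows from Lemma \ref{lem:J}. For density, suppose that $\kappa$ is constant for $w$. We add four small patches of long-range connections. Let $z_1,\dots,z_4$ be the points $(\pm L,0)$, $(0,\pm L)$, let $\chi\in\mathcal C_c^\infty$ be a radial probability density, and for $s>0$ and small $r$ put
\[w_r(z)=(1-sr)w(z)+\frac{s}{4r}\sum_{i=1}^4\chi\Big(\frac{z-z_i}r\Big).\]
This kernel is admissible, and it has the symmetries of the square if $w$ does. As $r\to0$ we have $w_r\rightsquigarrow w$ and $\limsup\|w_r-w\|_*\le Cs(1+L)^4$. Moreover $w_r^2\to w^2+\frac{s^2}{16}\|\chi\|_{L^2}^2\sum_i\delta_{z_i}$ weakly as measures. By (\ref{eq:Jconv}) and Lemma \ref{lem:cont}, the function $\kappa_r$ belonging to $w_r$ satisfies
\[\kappa_r(\theta)\to\kappa(\theta)-\frac{s^2\|\chi\|^2_{L^2}}{32(a_2-a_1)}S_L(\theta),\qquad S_L(\theta)=\sum_{i=1}^4\int\mu(x)\gamma(x-\theta\cdot z_i)dx .\]
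For every direction, $\int\mu\gamma=\int_{a_1}^{a_2}F''\,\Gamma(F)\,du$. As $|t|\to\infty$, the average of $\int\mu(x)\gamma(x\pm t)dx$ over both signs tends to $\frac12(\Gamma(a_1)+\Gamma(a_2))\int_{a_1}^{a_2}F''du$. Two of the numbers $\theta\cdot z_i$ vanish if $\theta$ is an axis direction, and none if it is a diagonal. So the difference of $S_L$ between these two directions tends to $2\Delta(F)\neq0$ as $L\to\infty$. Choose first $L$ large, then $s$ small, then $r$ small.
\end{proof}

\begin{remark}
For the sigmoid (\ref{eq:example}), the functions $F-\rho/2$ and $F''$ are odd about $u=\rho/2$ and have opposite signs. Hence $\Delta(F)=(1-\rho)\int_{a_1}^{a_2}F''(F-\rho/2)du$, which is negative whenever $\rho<1$. At $\rho=1$ and $I=0$ the model is, up to the self-interaction $w(0)/N$, the reversible Ising-Kac model, and $\kappa\equiv0$ by spin-flip symmetry.
\end{remark}

\begin{remark}
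The function $\kappa$ is also constant for rotation invariant kernels. Whenever $\kappa$ is constant, Theorem \ref{thm:main} confines coexistence to an interval of length $2N^{-1-\eta}$. We do not prove that it occurs at some point of that interval.
\end{remark}

\section{Proof of Proposition \ref{prop:front}}\label{sec:front}

We move the origin to the point of the line $\theta\cdot z=b$ closest to $j$, and work in the truncated network with $B$ centered there. Outside $B$ we start from $\sigma_0=F(u)$. Then $\|U_0-\phi\|_\infty\prec\eps$.

The displacement to be detected has size about $N^{-1/4}$. It exceeds the roughness $N^{-1/2}t_0^{1/4}$ of the wave, but both are too large for a second order expansion around a fixed profile. We therefore expand on intervals of length $\tau$ and straighten the wave after each of them.

\subsection{Straightening the Wave}

We use the usual modulation of a planar wave, cf.\ \cite{kapitula}. For small $f$ put
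\[\Psi(f)(x,y)=(\phi+g_f)(x-h_f(y),y).\]
If $\|U-\phi\|_\infty$ is small, the equation $\langle\psi,U(\cdot+h(y),y)-\phi\rangle=0$ has a unique small solution $h(y)$, by the implicit function theorem. Then
\[S(U)(x,y)=U(x+h(y),y)-\phi(x)-h(y)\phi'(x)\]
defines the inverse of $\Psi$, and $h_{S(U)}=h$.

\begin{lemma}\label{lem:res}
Let $f_s=e^{s\LL}f$ and $\hat U_s=\Psi(f_s)$. If $\|f_s\|_\sharp\le1$, then
\[\|\partial_s\hat U_s+\hat U_s-w\ast F(\hat U_s)\|_\infty\le C\|f_s\|_\sharp^2 .\]
\end{lemma}
\begin{proof}
Write $h,g$ for the components of $f_s$ and $\varsigma=\|f_s\|_\sharp$. Since $\LL\phi'=0$ and $w$ has compact support, $\LL f_s=\LL g-\LL(\phi'h)=O(\varsigma)$. Hence $\partial_sh=O(\varsigma)$, and
\[(\partial_s\hat U_s)(x+h(y),y)=\partial_sg-(\phi'+\partial_xg)\partial_sh=\LL f_s(x,y)+O(\varsigma^2).\]
On the other hand,
\[(w\ast F(\hat U_s))(x+h(y),y)=\int w(x-x',y-y')F\big((\phi+g)(x'+h(y)-h(y'),y')\big)dx'dy' .\]
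On the support of $w$ we have $h(y)-h(y')=O(\varsigma)$. So the argument of $F$ equals $\phi(x')+f_s(x',y')+\phi'(x')h(y)+O(\varsigma^2)$, and it differs from $\phi(x')$ by $O(\varsigma)$. The integral is therefore $\phi+WAf_s+\phi'h+O(\varsigma^2)$. Subtracting $\hat U_s(x+h(y),y)=\phi+f_s+\phi'h$ gives $\LL f_s+O(\varsigma^2)$ as well.
\end{proof}

\subsection{One Step}

We call a state \emph{tame} if $f=S(U)$ is defined and
\[\|f\|_\infty\le N^{-1/5},\qquad\|e^{s\LL}f\|_\sharp\le N^{-1/2+2\delta}(1+s)^{-1/4}\quad\text{for }0\le s\le\tau .\]
Define the deterministic functions
\[\Sigma_s^B(z)=\frac2N\sum_{j\in B}\int_0^sG_r(z,j)^2\gamma(x_j)dr,\qquad d=\int_0^\tau e^{(\tau-s)\LL}\Big(I+\frac1{2N}W\big(F''(\phi)\Sigma^B_s\big)\Big)ds,\]
where $x_j$ is the $x$-coordinate of $j$. By Lemma \ref{lem:semi}, $\|d\|_\infty\prec\tau^{3/2}/N$.

\begin{lemma}\label{lem:step}
Start the truncated network from a tame state with $f=S(U_0)$. Uniformly over such states,
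\begin{equation}\label{eq:V}
\|U_s-\Psi(e^{s\LL}f)\|_\infty\prec N^{-1/2}(1+s)^{1/4}\qquad(s\le\tau),
\end{equation}
and w.o.p.
\begin{equation}\label{eq:step}
S(U_\tau)=e^{\tau\LL}f+X_\tau+\zeta+d+\varrho ,
\end{equation}
where $E\zeta=0$, $\|\zeta\|_{\mathcal C^1}\prec N^{-2/3}$ and $\|\varrho\|_{\mathcal C^1}\prec N^{-1+4\delta}\tau^{1/2}$.
\end{lemma}
\begin{proof}
Let $\hat U_s=\Psi(e^{s\LL}f)$ and $V=U-\hat U$, so that $V_0=0$. By (\ref{eq:linf}), $\|\hat U_s-\phi\|_\infty\prec N^{-1/5}$. Let $P(s,r)$ be the propagator of $\hat\LL_s=-1+WF'(\hat U_s)$. It is deterministic. Since $\tau N^{-1/5}$ is a negative power of $N$, Duhamel's formula gives, on $L^\infty$,
\[\|P(s,r)\|\prec1,\qquad\|P(s,r)-e^{(s-r)\LL}\|\prec\tau N^{-1/5}.\]
By (\ref{eq:sde}) and Lemma \ref{lem:res},
\[dV=\Big(\hat\LL_sV+I+\tfrac12W\big(F''(\hat U_s)V^2\big)+O(\|V\|_\infty^3)+O\big(N^{-1+4\delta}(1+s)^{-1/2}\big)\Big)ds+dM .\]

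\emph{The linear term.} Put $\hat X_s=\int_0^sP(s,r)dM_r$. It has mean zero, and $\hat X_s-X_s=\int_0^sP(s,r)(\hat\LL_r-\LL)X_r\,dr$. So (\ref{eq:noise}) gives $\|\hat X_s-X_s\|_\infty\prec\tau^{5/4}N^{-7/10}\le N^{-2/3}$. As long as $\|V\|_\infty\le N^{-2/5}$, the equation for $V$ gives $\|V-\hat X\|_\infty\prec\tau N^{-4/5}$. The jumps of $V$ are $O(1/N)$, so w.o.p.\ this holds up to time $\tau$. Thus $\|V-X\|_\infty\prec N^{-2/3}$, which proves (\ref{eq:V}).

\emph{The quadratic term.} In the remaining terms of Duhamel's formula we may now replace $V$ by $X$, $\hat U$ by $\phi$ and $P$ by the semigroup. The total cost, including the cubic term, is $O_\prec(\tau^{5/4}N^{-7/6}+\tau^{5/2}N^{-6/5})$, which is smaller than $1/N$. Hence
\begin{equation}\label{eq:Vtau}
V_\tau=\hat X_\tau+\mathcal Q+O_\prec(N^{-1+4\delta}\tau^{1/2}),\qquad\mathcal Q=\int_0^\tau e^{(\tau-s)\LL}\Big(I+\tfrac12W\big(F''(\phi)X_s^2\big)\Big)ds,
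\end{equation}
and $\|\mathcal Q\|_\infty\prec\tau^{3/2}/N$.

We have $U_r=\phi+O_\prec(N^{-1/5})$ and $\frac d{dr}E\sigma_r(j)=-E\sigma_r(j)+EF(U_r(j))$. So the mean of the rate in (\ref{eq:bracket}) is $2\gamma(x_j)+O(e^{-r})+O_\prec(N^{-1/5})$. The It\^o isometry and (\ref{eq:l2}) give
\[N\,EX_s(z)^2=\Sigma_s^B(z)+O\big((1+s)^{-1/2}\big)+O_\prec(\tau^{1/2}N^{-1/5}).\]
Therefore $E\mathcal Q=d+O_\prec(\tau^{1/2}/N)$.

\emph{Straightening.} Let $\hat h,\hat g$ be the components of $e^{\tau\LL}f$. Taylor expansion of the equation defining $h$ gives
\[S(\hat U_\tau+V_\tau)=e^{\tau\LL}f+\mathcal TV_\tau+O_\prec(\|V_\tau\|_{\mathcal C^1}^2),\qquad\mathcal Tv=v(\cdot+\hat h)-\frac{\langle\psi,v(\cdot+\hat h)\rangle}{1+\langle\psi,\partial_x\hat g\rangle}\,\partial_x\hat g .\]
The error is $O_\prec(\tau^{1/2}/N)$ by (\ref{eq:V}). The map $\mathcal T$ is linear and deterministic, and $\|\mathcal Tv-v\|_\infty\prec N^{-1/5}\|v\|_{\mathcal C^1}$. Inserting (\ref{eq:Vtau}), we obtain (\ref{eq:step}) with
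\[\zeta=\mathcal T\hat X_\tau-X_\tau+\mathcal Q-E\mathcal Q .\]
The bounds pass from $L^\infty$ to $\mathcal C^1$ by interpolation.
\end{proof}

\subsection{Summation of the Steps}

Let $f_n=S(U_{n\tau})$, let $n_0=t_0/\tau$, and let $n^*$ be the first index at which the state is not tame. Since $\|f_0\|_{\mathcal C^1}\prec\eps$, (\ref{eq:linf}) shows that $n^*>0$ w.o.p. By the Markov property and Lemma \ref{lem:step}, w.o.p.\ for all $n\le n_0\wedge n^*$,
\begin{equation}\label{eq:sum}
f_n=e^{n\tau\LL}f_0+X_{n\tau}+\sum_{k<n}e^{(n-1-k)\tau\LL}(\zeta_k+d+\varrho_k).
\end{equation}
We set $\zeta_k=0$ for $k\ge n^*$, so that the $\zeta_k$ are martingale differences.

We estimate the terms by Lemma \ref{lem:semi}. To the sum over the $\zeta_k$ we apply Burkholder's inequality, for each functional of type $0$ or $1$. For $s\le\tau$ this gives
\begin{align}
\|f_n\|_\infty&\prec\eps+N^{-5/16}+t_0^{1/2}N^{-2/3}+t_0\tau^{1/2}/N,\label{eq:sup}\\
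\|e^{s\LL}f_n\|_\sharp&\prec\eps(1+n\tau+s)^{-1/2}+N^{-1/2}(1+s)^{-1/4}+N^{-2/3}+(t_0\tau)^{1/2}/N .\label{eq:sharp}
\end{align}
In (\ref{eq:sharp}) we used $\sum_{k<n_0}(1+k\tau)^{-1}\prec1$ for the martingale, and $\sum_{k<n_0}(1+k\tau)^{-1/2}\le Ct_0^{1/2}/\tau$ for the last term. Both right-hand sides are smaller than the bounds in the definition of tameness by a power of $N$. Hence $n^*>n_0$ w.o.p.

It remains to compute the displacement $h_{f_{n_0}}(y)$ for $|y|\le1$. The terms $\varrho_k$ contribute $O_\prec(N^{-1/4+4\delta}\tau^{-1/2})=O_\prec(N^{-1/4-1/250})$. The first three terms on the right of (\ref{eq:sup}) are smaller than this.

Up to time $N$, the semigroup moves mass farther than $CN$ only with negligible weight, as one sees from its exponential series. In the contribution of $d$ we may therefore replace $\Sigma^B_s$ by
\[\Sigma_s(x)=2\int_0^s\int G_r((x,0),z')^2\gamma(x')\,dz'\,dr .\]
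This is a function of $x$ alone, so the semigroup conserves $\langle\psi,\cdot\rangle$. We have $\langle\psi,1\rangle=(a_2-a_1)/Z$ and $w_\theta\ast\psi=\phi'/Z$. By Lemma \ref{lem:J}, each copy of $d$ contributes to $\langle\psi,f_{n_0}\rangle$ the amount
\[\frac1Z\int_0^\tau\Big((a_2-a_1)I+\frac1N\int_0^sJ(r)dr\Big)ds=\frac{(a_2-a_1)\tau}{ZN}\big(NI-\kappa(\theta)\big)+O\Big(\frac{\tau^{1/2}}N\Big).\]
Altogether
\begin{equation}\label{eq:speed}
h_{f_{n_0}}(y)=-\frac{(a_2-a_1)\,t_0}{ZN}\big(NI-\kappa(\theta)\big)+O_\prec(N^{-1/4-1/250}).
\end{equation}
Since $\eta<1/250$, this is at most $-2\beta N^{-1/4-\eta}$ w.o.p., for some $\beta>0$ independent of $\theta$.

Finally we apply (\ref{eq:V}) at time $t_0$ with $s\le D$. By (\ref{eq:sharp}), $\|e^{s\LL}f_{n_0}\|_\sharp\prec N^{-1/2}$. So during this time the displacement changes by $O_\prec(N^{-1/2})$, and the remainder $g$ is $O_\prec(N^{-1/2})$. Hence w.o.p.\ $U_t(j)\ge u'(j)$ for all $t\in[t_0,t_1]$. Neuron $j$ has a mark in this interval w.o.p., and the proposition follows. \qed

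\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We say that a trajectory is \emph{active} on a set at time $t$ if $\sigma_t(j)\ge\omega_t^{a_2-\eps}(j)$ for all neurons $j$ in the set. In this section we only consider trajectories that dominate $\sigma^-$.

The process $1-\sigma$ is a network of the same kind, with gain function $1-F(1-u)$ and an input which differs from $-I$ by a negligible amount. Its function $\kappa$ is the negative of ours. So it suffices to prove the following two statements.
\begin{enumerate}[(A)]
\item If $NI\ge\kappa_-+\frac12N^{-\eta}$, then $m^+\ge a_2-o(1)$.
\item If $NI\ge\kappa_++\frac12N^{-\eta}$, then $m^-=m^+$.
\end{enumerate}
The bounds $m^-\ge a_1-o(1)$ and $m^+\le a_2+o(1)$ in part (i) follow from Lemma \ref{lem:hom}(a) and this symmetry.

\subsection{Local Events}

Lemma \ref{lem:hom} and Proposition \ref{prop:front} concern one neuron $j$ and one initial state at some time $s$. Intersect the event in question with the event that the influence paths of $j$ stay in $B(j,N^3)$. If the initial state is a field $\omega_s^u$, require also that every neuron in this ball has a mark in $(s-D,s]$. The resulting event holds w.o.p.\ and depends only on the marks in this ball and in the relevant time interval. On it, by monotonicity, the lower bound at $j$ holds for \emph{every} trajectory that dominates the given initial state on $B(j,N^3)$ and has the same or a larger input. In the case of Lemma \ref{lem:hom}(c), all such trajectories with the given input agree at $j$.

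Let $n_1=\lceil N^{1/4+2\eta}\rceil$, $T=n_1t_1$ and $R=N^4$. Note that $T\le N^{3/2}$.

\begin{lemma}\label{lem:adv}
Let $NI\ge\kappa(\theta)+\frac12N^{-\eta}$. For every neuron $j$ and time $t$ there is an event of overwhelming probability, determined by the marks in $B(j,2R)\times(t-2D,t+T]$, on which the following holds. Every trajectory that is active on
\[\{z\in B(j,R):\theta\cdot(z-j)\ge1\}\]
at time $t$ is active at $j$ at time $t+T$.
\end{lemma}
\begin{proof}
Put $x=\theta\cdot(z-j)$. By Lemma \ref{lem:hom}(a), we may assume that $\sigma_t\ge\sigma_t^-\ge\omega_t^{a_1-\eps/2}$ on $B(j,R)$. Since $\phi(-D)\le a_1+\eps/2$, it follows that $\sigma_t\ge\omega_t^u$ on $B(j,R)$ with $u=\phi(x-1-D)-\eps$.

Apply the local form of Proposition \ref{prop:front} $n_1$ times to all neurons of a ball whose radius decreases by $N^3$ in each step. Only polynomially many events are used. The profile moves by $n_1\beta N^{-1/4-\eta}\ge\beta N^\eta\ge2D+1$. At the end we have $\sigma_{t+T}(j)\ge\omega_{t+T}^{\phi(D)-\eps/2}(j)$, and $\phi(D)-\eps/2\ge a_2-\eps$.
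\end{proof}

\subsection{Stability of the Active State}

We use the following special case of Toom's theorem \cite{toom}. Let $\mathcal A=\{(1,-1),(1,0),(1,1)\}$, and let some points of $\Z^2\times\mathbb N_0$ be \emph{faulty}. Suppose that $\xi_0\equiv1$, and that $\xi_{n+1}(k)=1$ whenever $(k,n)$ is not faulty and $\xi_n\equiv1$ on $k+\mathcal A$ or on $k-\mathcal A$. The convex hulls of $\mathcal A$ and $-\mathcal A$ are disjoint, so the rule is an eroder. The theorem states that if every finite set $E$ is entirely faulty with probability at most $p^{|E|}$, then $\sup_{k,n}P(\xi_n(k)=0)\to0$ as $p\to0$.

To prove (A), choose $\theta$ with $\kappa(\theta)=\kappa(-\theta)=\kappa_-$. Suppose that a trajectory is active on a rectangle $\{|x|\le s,\ |y|\le s'\}$ with $s\ge2R$. Apply Lemma \ref{lem:adv} with direction $\theta$ to neurons with $x<0$, and with direction $-\theta$ to the others. On the corresponding events the trajectory is active on $\{|x|\le s+1,\ |y|\le s'-R\}$ a time $T$ later.

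Tile the plane by rectangles $\mathcal B_k$, $k\in\Z^2$, with side $4R$ in direction $\theta$ and side $4R^2$ in direction $\theta^\perp$. Put $T'=4RT$. After $4R$ steps, an active column of three rectangles has spread to the two rectangles adjacent to its middle one. Call $(k,n)$ faulty if one of the events needed to spread to $\mathcal B_k$ from $k+\mathcal A$ or from $k-\mathcal A$ during $[nT',(n+1)T']$ fails.

There are polynomially many such events, so a fault has negligible probability. They depend on marks in a bounded number of neighboring space-time blocks. Hence the hypothesis of Toom's theorem holds with negligible $p$. Start from all ones, and let $\xi_n(k)$ indicate that the trajectory is active on $\mathcal B_k$ at time $nT'$. We obtain $E\sigma_{nT'}(0)\ge F(a_2-\eps)-o(1)$, uniformly in $n$. Letting $n\to\infty$ proves (A).

\subsection{Uniqueness of the Stationary State}

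Under the hypothesis of (B), Lemma \ref{lem:adv} is available for all directions. As in \cite{weinberger}, this makes large balls grow. Suppose a trajectory is active on $B(z,s)$ with $s\ge2R^2$. For a neuron $j\in B(z,s+\frac12)$, let $\theta$ point from $j$ to $z$. Since $(s-\frac12)^2+R^2\le s^2$, the set in Lemma \ref{lem:adv} lies in $B(z,s)$. So on the corresponding events the trajectory is active on $B(z,s+\frac12)$ a time $T$ later.

Let $s_0=2R^2$, let $\mathcal B_k=B((ks_0,0),s_0)$ for $k\in\Z$, and let now $T'=(2s_0+2R+1)T$. For $k+n$ even we obtain an event $\mathcal O(k,n)$ of overwhelming probability on which the following hold.
\begin{enumerate}[(O1)]
\item All trajectories that are active on $\mathcal B_k$ at time $nT'$ are active on $\mathcal B_{k-1}\cup\mathcal B_{k+1}$ at time $(n+1)T'$, and they all agree there.
\item Every trajectory that equals $1$ on the $N^3$-neighborhood of $\mathcal B_k$ at time $nT'-2D$ is active on $\mathcal B_k$ at time $nT'$.
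\end{enumerate}
For (O1), the ball reaches radius $2s_0+R$ at time $(n+1)T'-T$, and we use Lemma \ref{lem:hom}(c) in the last step. Property (O2) follows from Lemma \ref{lem:hom}(b) and monotonicity. The event $\mathcal O(k,n)$ depends only on marks within distance $Cs_0$ of $\mathcal B_k$ during $(nT'-2D,(n+1)T']$.

Call $(k,n)$ open if $\mathcal O(k,n)$ occurs. This is an oriented site percolation with bounded range of dependence, in which a site is closed with negligible probability $p$. For $m\ge1$ let $\mathcal C_m$ be the set of $k$ for which an open path leads from $(k,-m)$ to one of the sites $(\pm1,-1)$. Let $H$ be the first $m$ with $\mathcal C_m=\emptyset$. The standard contour estimate \cite[Sect.~10]{durrett} gives
\begin{equation}\label{eq:contour}
P(H=m)\le(Cp^c)^m,\qquad1\le m<\infty .
\end{equation}
The set $\mathcal C_m$ is measurable with respect to the $\sigma$-field $\mathcal G_m$ generated by the marks after time $-mT'-2D$.

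We claim that $\sigma_0^-(0)=\sigma^+_0(0)$ almost surely on $\{H=\infty\}$. If $\mathcal C_m\ne\emptyset$, let $k$ be its smallest element. Let $E_m$ be the event that, in the unit time interval before $-mT'-2D$, every neuron in the $N^3$-neighborhood of $\mathcal B_k$ has a mark and all these marks have labels at most $F(I)$. Since $U\ge I$, this sets all these neurons to $1$. We have $E_m\in\mathcal G_{m+1}$, and on $\{\mathcal C_m\neq\emptyset\}$ the probability $P(E_m\mid\mathcal G_m)$ is bounded below by a positive constant independent of $m$. By L\'evy's conditional Borel-Cantelli lemma, some $E_m$ occurs almost surely on $\{H=\infty\}$. By (O2), both $\sigma^-$ and $\sigma^+$ are then active at the start of an open path, and (O1) proves the claim.

We conclude with a self-improving inequality in the spirit of \cite{holley}. Put $\pi=m^+-m^-$, which is the probability that $\sigma^-$ and $\sigma^+$ differ at a given neuron and time. If they differ at neuron $0$ at time $0$, then $H=m$ for some finite $m$. They must then also differ at time $-(m+1)T'$ at some neuron of $\mathcal I_m=\mathcal I(0;-(m+1)T',0)$. The event $\{H=m\}$ and the set $\mathcal I_m$ depend only on marks after that time, so they are independent of the states at that time. By the Cauchy-Schwarz inequality and (\ref{eq:contour}),
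\[\pi\le\pi\sum_{m\ge1}E\big(|\mathcal I_m|;\,H=m\big)\le\pi\sum_{m\ge1}CN^3(mT')^2(Cp^c)^{m/2}\le\frac\pi2\]
for large $N$, because $T'$ is polynomial in $N$ and $p$ is negligible. Hence $\pi=0$. This proves (B) and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
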